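\documentclass[11pt]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{definition}
\newtheorem*{hyp}{Hypothesis $\mathscr H_\alpha$}
\newtheorem*{pcc}{Montgomery's Pair Correlation Conjecture}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}

\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\E}{\mathbb E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\one}{\mathbf 1}

\title[A central limit theorem near the zeros]{An Unconditional Central Limit Theorem for the\\ Riemann Zeta-function Near its Zeros}
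\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\rho=\beta+i\gamma$ run over the nontrivial zeros of the zeta-function with $0<\gamma\le T$. We prove unconditionally that $\log\zeta(\rho+z)$, corrected for the zeros within $1/\log T$ of $\rho+z$, obeys a complex Gaussian law, uniformly in a wide range of $z$. For $0\le\Re z\ll1/\log T$ the error is $O(1/\sqrt{\log\log T})$. \c{C}i\c{c}ek had obtained a law of this kind with a larger error, assuming the Riemann hypothesis and the pair correlation conjecture. We determine exactly when the correction for zeros other than $\rho$ may be omitted. We also show unconditionally that Hejhal's law for $\log|\zeta'(\rho)|$ holds, with the same error, on a set containing more than two thirds of the zeros. On the Riemann hypothesis, the error term is best possible.
\end{abstract}

\maketitle

\section{Introduction}

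Bohr and Jessen \cite{BJ} found that $\log\zeta(\sigma+it)$ has a limiting distribution on each fixed line $\sigma>\frac12$. On the critical line the values spread out. By Selberg's central limit theorem \cite{S46,S92,Tsang}, the real and imaginary parts of $\log\zeta(\frac12+it)$, for $T\le t\le2T$, are approximately Gaussian with mean $0$ and variance $\frac12\log\log T$. The classical bounds for the errors in the two distribution functions are, respectively,
\begin{equation}\label{old}
O\bigg(\frac{(\log\log\log T)^2}{\sqrt{\log\log T}}\bigg)
\qquad\text{and}\qquad
O\bigg(\frac{\log\log\log T}{\sqrt{\log\log T}}\bigg).
\end{equation}
We define $\arg\zeta(s)$ by continuous variation along the horizontal ray from $+\infty$ to $s$. If the ray contains a zero, we take the mean of the limits from above and below.

Our subject is the discrete problem, in which $\zeta$ is sampled near its nontrivial zeros $\rho=\beta+i\gamma$. Zeros are listed with multiplicity, and a second copy of $\rho$ counts as another zero. We write
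\[
L=\log T,\qquad N(T)=\#\{0<\gamma\le T\}=\frac{TL}{2\pi}+O(T),\qquad
\Phi(I)=\frac1{\sqrt{2\pi}}\int_Ie^{-x^2/2}\,dx.
\]
Earlier work assumes the Riemann hypothesis (RH) together with one of the following statements. We regard both as statements about ordinates, which do not include RH.

\begin{hyp}
Let $\alpha>0$. For $0<y<1$, consider the proportion of zeros with $0<\gamma\le T$ whose ordinate is within $y/L$ of that of another zero. Its upper limit as $T\to\infty$ is $O(y^\alpha)$.
\end{hyp}

\begin{pcc}[\cite{M}]
For fixed $a<b$, the number of ordered pairs of zeros, apart from the pairs $(\rho,\rho)$, with $0<\gamma,\gamma'\le T$ and $a\le(\gamma-\gamma')L/2\pi\le b$ is asymptotic to
\[
N(T)\int_a^b\Big(1-\frac{\sin^2\pi x}{(\pi x)^2}\Big)dx.
\]
\end{pcc}

Assuming RH, $\mathscr H_\alpha$ and simplicity of the zeros, Hejhal \cite{H} proved that $\log(|\zeta'(\rho)|/L)$ is asymptotically Gaussian with variance $\frac12\log\log T$. \c{C}i\c{c}ek \cite{C} supplied the first error term in \eqref{old}. Her main theorem concerns shifts $z=u+iv$ with $0<u\ll1/L$ and $v\ll(\log\log T)^6/L$. It asserts, on RH and the pair correlation conjecture, that for an interval $I$
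\begin{equation}\label{cicek}
\frac1{N(T)}\#\bigg\{0<\gamma\le T:\frac{\log|\zeta(\rho+z)|-M_*(\rho,z)}{\sqrt{\frac12\log\log T}}\in I\bigg\}
=\Phi(I)+O\bigg(\frac{(\log\log\log T)^2}{\sqrt{\log\log T}}\bigg).
\end{equation}
Here $M_*(\rho,z)=m(\rho+iv)(\log(euL_*)-uL_*)$, where $m$ denotes multiplicity and $L_*\asymp L/(\log\log T)^6$. This term corrects for a zero lying exactly at $\rho+iv$. She also treated $\arg\zeta(\rho+z)$ on RH, with the second error term in \eqref{old}. Later work concerns Dirichlet $L$-functions sampled at the zeros \cite{CGK}, and Selberg's theorem weighted by linear statistics of the zeros \cite{FGM}.

We show that both hypotheses can be dropped, and the error term reduced, if one corrects for all the zeros close to $\rho+z$. Put
\[
M(s)=\sum_{|s-\rho'|<1/L}\log\big(|s-\rho'|L\big),\qquad \cL(s)=\log\zeta(s)-M(s).
\]
The real part of $\cL$ extends continuously to the zeros. Throughout,
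\begin{equation}\label{range}
z=u+iv,\qquad 0\le u\le\tfrac1{10},\qquad|v|\le T,\qquad\Psi=\log\min(L,1/u).
\end{equation}
When $u\ll1/L$, one may replace $\Psi$ by $\log\log T$ in Theorems \ref{main} and \ref{criterion}.

\begin{thm}\label{main}
Uniformly for $z$ in the range \eqref{range} and for all intervals $I_1,I_2$,
\[
\frac1{N(T)}\#\bigg\{0<\gamma\le T:\frac{\log\zeta(\rho+z)-M(\rho+z)}{\sqrt{\Psi/2}}\in I_1+iI_2\bigg\}
=\Phi(I_1)\Phi(I_2)+O\bigg(\frac1{\sqrt\Psi}\bigg).
\]
\end{thm}

Since $M$ is real, the argument needs no correction. For the modulus, we next keep only the contribution of $\rho$ itself to $M(\rho+z)$. Let
\[
\ell(\rho,z)=\log\frac{|\zeta(\rho+z)|}{\min(1,|z|L)}\quad(z\ne0),\qquad
\ell(\rho,0)=\log\frac{|\zeta'(\rho)|}L,
\]
where the value $-\infty$ is allowed, and let
\[
\Delta(z)=\sup_{I\text{ an interval}}\bigg|\frac1{N(T)}\#\bigg\{0<\gamma\le T:\frac{\ell(\rho,z)}{\sqrt{\Psi/2}}\in I\bigg\}-\Phi(I)\bigg|.
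\]
Let $\eta(\rho,z)/L$ be the distance from $\rho+z$ to the nearest zero other than $\rho$. Let $\cN(z,y)$ be the proportion of zeros with $0<\gamma\le T$ for which $\eta(\rho,z)\le y$.

\begin{thm}\label{criterion}
Uniformly in the range \eqref{range} and for $0<y\le1$,
\[
\Delta(z)\ll\cN(z,y)+\frac{1+\log(1/y)}{\sqrt\Psi}.
\]
If $z=z(T)$ and $\Psi\to\infty$, then $\Delta(z)\to0$ if and only if $\cN(z,e^{-\varepsilon\sqrt\Psi})\to0$ for every fixed $\varepsilon>0$.
\end{thm}

\begin{cor}\label{cases}
The following hold in the range \eqref{range}.
\begin{enumerate}
\item[(a)] On RH alone, $\Delta(z)\ll\big(1+\log^+\frac1{uL}\big)\Psi^{-1/2}$ for all $u>0$.
\item[(b)] Unconditionally, $\Delta(z)\ll\Psi^{-1/2}+e^{-cuL}$ with an absolute constant $c>0$.
\item[(c)] Unconditionally, given $u$ and a subinterval of $[-T,T]$ of length $1/L$, we have $\Delta(z)\ll\Psi^{-1/2}\log\Psi$ for all $v$ in the subinterval outside a set of relative measure $O(\Psi^{-10})$.
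\item[(d)] The pair correlation conjecture alone gives $\Delta(z)\to0$ uniformly for $z\ll1/L$, and $\mathscr H_\alpha$ alone gives $\Delta(0)\to0$.
\end{enumerate}
\end{cor}

Thus on RH no spacing hypothesis is needed once $uL\ge\exp(-o(\sqrt{\log\log T}))$. At $z=0$ we obtain the following result without any hypothesis. Let $\kappa_0=\frac32-\frac1{\sqrt2}\cot\frac1{\sqrt2}=0.6725\ldots$.

\begin{thm}\label{twothirds}
Fix $0<\kappa<\kappa_0$. For every interval $I$, the number of simple zeros on the critical line with
\[
0<\gamma\le T\qquad\text{and}\qquad\frac{\log(|\zeta'(\rho)|/\log T)}{\sqrt{\frac12\log\log T}}\in I
\]
is at least $N(T)\big(\kappa\Phi(I)-O_\kappa(1/\sqrt{\log\log T})\big)$. Moreover, for large $T$ one can select at least $\kappa N(T)$ simple critical zeros with $0<\gamma\le T$ so that, for every $I$, the proportion of them satisfying this condition is $\Phi(I)+O_\kappa(1/\sqrt{\log\log T})$.
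\end{thm}

The case $I=\mathbb R$ is the theorem of \cite{AF} (see also \cite{La1}), whose rank--trace inequality we use. In the other direction, $\ell(\rho,0)\le\Re\cL(\rho)$. So for $I=[a,\infty)$, Theorem \ref{main} bounds the same count by $N(T)(\Phi(I)+O(1/\sqrt{\log\log T}))$. Our last theorem shows that the rate is sharp.

\begin{thm}\label{sharp}
Assume RH and fix $A\ge1$. For large $T$ and real $0\le u\le A/L$ we have $\Delta(u)\gg_A1/\sqrt{\log\log T}$. In particular,
\[
\Delta(u)\asymp_A\frac1{\sqrt{\log\log T}}\qquad\text{for}\quad\frac1A\le uL\le A.
\]
\end{thm}

On RH we have $M(\rho+1/L)=0$, so the error term of Theorem \ref{main} cannot then be improved. To our knowledge all four theorems are new even on RH. It is reported in \cite{Xu} that Alp\"oge has announced a proof of RH. We have not seen that proof and do not use it. It would make Corollary \ref{cases}(a) and Theorem \ref{sharp} unconditional.

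We do not prove that $\Delta(z)\to0$ for every $z\ll1/L$ without a spacing hypothesis. At $z=0$ this would imply that almost all zeros are simple. Theorem \ref{criterion} identifies exactly what is missing.

The main step in the proofs is Proposition \ref{Rmoments}. It says that the remainder in Selberg's approximation to $\log\zeta$ is bounded on average against the square of \emph{any} short Dirichlet polynomial. We use it with polynomials which confine the sum over primes to an interval of length $1$. Their construction uses the division of the primes into blocks due to Harper \cite{Ha} and to Radziwi\l\l{} and Soundararajan \cite{RS}. The idea of detecting such intervals by Dirichlet polynomials is taken from Arguin, Bourgade and Radziwi\l\l{} \cite{ABR}. Hagen and Heap \cite{HH} have recently used it to treat moderate deviations in Selberg's theorem.

Section \ref{s2} contains the approximate formula for $\cL$, and Section \ref{s3} some inequalities for Dirichlet polynomials. The weighted moments are estimated in Section \ref{s4}. The four theorems are then proved in order in Sections \ref{s5}--\ref{s8}.

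We take $T$ large, and $p$ always denotes a prime. We put $\theta=10^{-3}$ and $X=T^\delta$, where $0<\delta\le\theta/100$ is sufficiently small. Implied constants may depend on $\delta$, which is an absolute constant except in Section \ref{s72}.

\section{Approximate Formulas}\label{s2}

Let $\cI=\{t:\sqrt T\le|t|\le3T\}$. Selberg's weights are
\[
\Lambda_X(n)=\Lambda(n)\,\frac{(\log^+(X^3/n))^2-2(\log^+(X^2/n))^2+(\log^+(X/n))^2}{2\log^2X}.
\]
They satisfy $0\le\Lambda_X\le\Lambda$, equal $\Lambda(n)$ for $n\le X$, and vanish for $n\ge X^3$. Put
\[
Q(s)=\sum_n\frac{\Lambda_X(n)}{n^s},\qquad D(s)=\sum_{n\ge2}\frac{\Lambda_X(n)}{n^s\log n},\qquad
\sigma_t=\frac12+2\max\Big(\frac2{\log X},\ \max_\rho\big(\beta-\tfrac12\big)\Big),
\]
where $\rho$ runs over the zeros with $|t-\gamma|\le X^{3|\beta-1/2|}/\log X$. Let $E(t)=|Q(\sigma_t+it)|+L$. For $t\in\cI$, Selberg \cite[\S4]{S46} proved unconditionally that
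\begin{gather}
\frac{\zeta'}\zeta(\sigma+it)=-Q(\sigma+it)+O\big(X^{1/4-\sigma/2}E(t)\big)\qquad(\sigma\ge\sigma_t),\label{sel1}\\
\sum_\rho\frac{\sigma_t-\frac12}{|\sigma_t+it-\rho|^2}\ll E(t).\label{sel2}
\end{gather}
Our approximating polynomial is
\[
\cP(t)=\cP_u(t)=\sum_p\sum_{n\in\{p,p^2\}}\frac{\Lambda_X(n)}{n^{1/2+u+it}\log n}.
\]
The remainder will be measured by $R(t)=e^{\lambda(t)}Q^*(t)$, where
\[
\lambda(t)=\sup_{|t'-t|\le1/L}\big(\sigma_{t'}-\tfrac12\big)\log X,\qquad
Q^*(t)=1+\frac1L\sup_{\substack{|t'-t|\le1/L\\ \sigma\ge1/2}}|Q(\sigma+it')|.
\]

\begin{lem}\label{approx}
Let $t\in\cI$ and $|t'-t|\le1/L$.
\begin{enumerate}
\item[(i)] There are $O(R(t))$ zeros with $|\gamma-t|\le3/L$, and each satisfies $2|\beta-\frac12|\log X\le\lambda(t)$.
\item[(ii)] We have $\cP_u'(t')\ll LR(t)$.
\item[(iii)] For $0\le b\le1$, we have $\cL(b+u+it')=\cP_u(t)+O\big((1+L|b-\frac12|)^3R(t)\big)$.
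\end{enumerate}
\end{lem}

\begin{proof}
Let $d=\sigma_t-\frac12$. If $|\gamma-t|\le1/\log X$, then both $\rho$ and $1-\bar\rho$ enter the definition of $\sigma_t$. Hence $|\beta-\frac12|\le d/2$ and $|\sigma_t+it-\rho|\le2d$. By \eqref{sel2} there are $\ll dE(t)\ll\lambda(t)Q^*(t)$ such zeros, which proves (i). We also see that every point $\sigma+it$ with $\sigma\ge\sigma_t$ is at distance at least $1/\log X$ from all zeros.

Cubes and higher powers of primes contribute $O(1)$ to $D$ and to $Q=-D'$ when $\sigma\ge\frac12$. This gives (ii).

For (iii), write $s=b+u+it'$, $s_1=\max(b+u,\sigma_{t'})+it'$ and $K=(1+L|b-\frac12|)\lambda(t)$. Both $s$ and $s_1$ are within $O(K/L)$ of $\frac12+u+it$. Integrating \eqref{sel1} gives
\begin{equation}\label{logsel}
\log\zeta(\sigma+it')=D(\sigma+it')+O\big(X^{1/4-\sigma/2}Q^*(t)\big)\qquad(\sigma\ge\sigma_{t'}).
\end{equation}
Therefore $\log\zeta(s_1)=\cP_u(t)+O(KQ^*(t))$. Since $M(s_1)=0$, this settles the case $s=s_1$.

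Otherwise $s_1=\sigma_{t'}+it'$, and \eqref{sel1} and \eqref{sel2} give
\[
\frac{\zeta'}\zeta(s_1)\ll LQ^*(t),\qquad\sum_\rho|s_1-\rho|^{-2}\ll L^2Q^*(t).
\]
By the Hadamard product, $(\zeta'/\zeta)'(w)=-\sum_\rho(w-\rho)^{-2}+O(1)$ on the segment from $s_1$ to $s$. Two integrations yield
\[
\log\zeta(s)=\log\zeta(s_1)+(s-s_1)\frac{\zeta'}\zeta(s_1)
+\sum_\rho\Big(\log\frac{s-\rho}{s_1-\rho}-\frac{s-s_1}{s_1-\rho}\Big)+O(1),
\]
where the logarithms in the sum have imaginary parts in $[-\pi,\pi]$. If the segment contains a zero, we take limits from above and below.

Put $r=|s-s_1|+1/L\ll K/L$. The zeros with $|s_1-\rho|>2r$ contribute $O(K^2Q^*(t))$ to the sum, and they do not occur in $M(s)$. There are $O(K^2Q^*(t))$ other zeros. Each has $1/L\le|s_1-\rho|\le2r$, and so contributes $\min(0,\log(|s-\rho|L))+O(K)$. Hence $\cL(s)=\cP_u(t)+O(K^3Q^*(t))$, and (iii) follows because $\lambda^3\ll e^\lambda$.
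\end{proof}

Taking $b=\frac12$ and $u=0$, we may write the Riemann--von Mangoldt formula as
\begin{equation}\label{RvM}
N(t)=\frac t{2\pi}\log\frac t{2\pi e}+\frac1\pi\Im\cP_0(t)+O(R(t))\qquad(t\in\cI,\ t>0).
\end{equation}

\section{Some Preliminary Lemmas}\label{s3}

A \emph{polynomial of length $x$} will mean a sum $F(t)=\sum a_rr^{-it}$ over reduced positive fractions $r=m/n$ with $mn\le x$. We put $\|F\|^2=\sum|a_r|^2$. Lengths multiply under products. Conjugation and translation in $t$ preserve both length and norm.

Let the $\chi(p)$ be independent and uniformly distributed on the unit circle. A function of the numbers $p^{-it}$ becomes a random variable when each $p^{-it}$ is replaced by $\chi(p)$, and $\E$ always refers to this substitution. Thus $\E|F|^2=\|F\|^2$. If the frequencies $\log r$ of $F$ are $d$-separated, then the Montgomery--Vaughan inequality \cite{MV} gives, for any interval $I$,
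\begin{equation}\label{MV}
\int_I|F(t)|^2\,dt=\big(|I|+O(1/d)\big)\|F\|^2.
\end{equation}
For length $x$ we may take $d=x^{-2}$. Termwise integration also gives
\begin{equation}\label{mean}
\int_IF(t)\,dt=|I|\,\E F+O(x^2\|F\|).
\end{equation}

\begin{lem}\label{mult}
For finitely many $p$, let $h_p\ge0$ be a function of $\chi(p)$ with $|h_p-1|\le b_p$. If $F$ has length $x$ and $\varepsilon>0$, then
\[
\E\Big[|F|^2\prod_ph_p\Big]\le x^\varepsilon\|F\|^2\prod_p\Big(\max(1,\E h_p)+\frac{2b_p^2}{\varepsilon\log p}\Big).
\]
\end{lem}

\begin{proof}
Fix $p$. Let $C_p$ be the corresponding factor on the right, and put $q=\varepsilon\log p$. Let $f=\sum_{k\in\mathbb Z}c_k\chi(p)^k=c_0+f_1$ be a finite sum. We claim that
\[
\E[h_p|f|^2]\le C_p\big(|c_0|^2+(1+q)\|f_1\|^2\big)\le C_p\sum_k|c_k|^2p^{\varepsilon|k|}.
\]
If $b_p\ge q/2$, this holds because $h_p\le1+b_p\le C_p$. If $b_p<q/2$, then $\E f_1=0$ gives
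\[
\E[h_p|f|^2]\le|c_0|^2\,\E h_p+2b_p|c_0|\|f_1\|+(1+q/2)\|f_1\|^2.
\]
The middle term is at most $2b_p^2|c_0|^2/q+q\|f_1\|^2/2$, and the claim follows.

So multiplication by $\sqrt{h_p}$ has norm at most $\sqrt{C_p}$ as a map from the Hilbert space with squared norm $\sum|c_k|^2p^{\varepsilon|k|}$ to $L^2$. Take the tensor product over $p$, with $h_p=1$ at any further primes occurring in $F$. Operator norms multiply, and the squared norm of $F$ in the product space is $\sum|a_{m/n}|^2(mn)^\varepsilon\le x^\varepsilon\|F\|^2$.
\end{proof}

\begin{lem}\label{sums}
Let $V=\sum_{p\le T}V_p$, where $V_p$ is a function of $\chi(p)$ with mean $0$ and $|V_p|\le b_p$. Let $F$ have length $x\le T$.
\begin{enumerate}
\item[(i)] If every $V_p$ is real and $b_p\le1$, then for $\varepsilon>0$
\[
\E[e^V|F|^2]\le x^\varepsilon\|F\|^2\exp\Big(\frac12\E V^2+\sum_pb_p^3+\sum_p\frac{8b_p^2}{\varepsilon\log p}\Big).
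\]
\item[(ii)] For fixed $k>0$ we have $\E[|V|^k|F|^2]\ll_kb^k\|F\|^2$, where $b^2=\sum_pb_p^2L/\log p$.
\end{enumerate}
\end{lem}

\begin{proof}
For (i), take $h_p=e^{V_p}$ in Lemma \ref{mult}. Then $|h_p-1|\le2b_p$ and $\E h_p\le1+\frac12\E V_p^2+b_p^3$. For (ii), apply (i) with $\varepsilon=1/L$ to $\pm\Re V/b$ and $\pm\Im V/b$.
\end{proof}

We shall also use the following consequence of Mertens' estimates:
\begin{equation}\label{mertens}
\sum_p\frac{\min(1,h\log p)^2}{p\log p}\ll h\qquad(h>0).
\end{equation}

\section{Moment Calculations}\label{s4}

In this section we prove the following estimate.

\begin{prop}\label{Rmoments}
For every polynomial $F$ of length $T^\theta$,
\[
\int_{\cI}R(t)^{10}|F(t)|^2\,dt\ll T\|F\|^2.
\]
\end{prop}

We follow Selberg's use of a mollifier to detect zeros. The mollifier must be very smooth if we are to allow an arbitrary $F$ in the argument below.

\subsection{A Mollified Second Moment}
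Fix $\psi:\mathbb R\to[0,1]$, supported in $[-1,1]$ and equal to $1$ on $[-\frac12,\frac12]$, such that
\[
\psi(x)=\int\tilde\psi(\xi)e^{-i\xi x}\,d\xi,\qquad\tilde\psi(\xi)\ll\exp(-|\xi|^{2/3}).
\]
Any such cutoff in the Gevrey class of order $4/3$ will do. Put $y=T^{10\theta}$ and
\[
B(s)=\sum_n\frac{\mu(n)}{n^s}\,\psi\Big(\frac{\log n}{\log y}\Big).
\]

\begin{lem}\label{moll}
If $F$ has length $T^\theta$ and $\frac12\le\sigma\le2$, then
\[
\int_{1\le|t|\le4T}|\zeta(\sigma+it)B(\sigma+it)-1|^2|F(t)|^2\,dt\ll T^{1-\theta(\sigma-1/2)}\|F\|^2.
\]
\end{lem}

\begin{proof}
Fix a smooth $\phi\ge0$ supported in $[1,2]$ and positive on $(1,2)$. For coprime $h,k\le U^{1/10}$, the twisted second moment formula states that
\[
\int|\zeta(\tfrac12+it)|^2\Big(\frac hk\Big)^{-it}\phi\Big(\frac tU\Big)dt
=\frac1{\sqrt{hk}}\int\Big(\log\frac t{2\pi hk}+2\gamma_0\Big)\phi\Big(\frac tU\Big)dt+O(U^{1/2}),
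\]
where $\gamma_0$ is Euler's constant. This follows by polarisation from \cite[Theorem 1]{BCR}.

Write $|B(\frac12+it)F(t)|^2=\sum c_{h/k}(h/k)^{-it}$. This polynomial has length $T^{22\theta}$, and $\sum|c_{h/k}|\le T^{22\theta}\|F\|^2$. Let $C(\alpha)=\sum c_{h/k}(hk)^{-1/2-\alpha}$. For $U\ge\sqrt T$ we obtain
\begin{equation}\label{dyadic}
\int|\zeta B(\tfrac12+it)|^2|F(t)|^2\phi(t/U)\,dt\ll U\big(|C(0)|\log U+|C'(0)|+\|F\|^2\big).
\end{equation}

Let $|\alpha|\le1/L$. The random variable attached to $B(\frac12+it)$ is
\[
B_\chi=\int\tilde\psi(\xi)\prod_{p\le T}\big(1-\chi(p)p^{-1/2-i\xi/\log y}\big)\,d\xi.
\]
The Fourier expansion of the Poisson kernel gives
\[
C(\alpha)=\E\bigg[|B_\chi F|^2\prod_{p\le T}\frac{1-p^{-1-2\alpha}}{(1-\chi(p)p^{-1/2-\alpha})(1-\overline{\chi(p)}p^{-1/2-\alpha})}\bigg].
\]
Here $\prod_{p\le T}|1-p^{-1-2\alpha}|\ll1/L$. By the inequalities of Cauchy--Schwarz and Minkowski,
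\[
|C(\alpha)|\ll\frac1L\max_{|\alpha'|\le1/L}\bigg(\int|\tilde\psi(\xi)|\Big(\E\Big[|F|^2\prod_{p\le T}|1+f_p|^2\Big]\Big)^{1/2}d\xi\bigg)^2,
\]
where
\[
1+f_p=\frac{1-\chi(p)p^{-1/2-i\xi/\log y}}{1-\chi(p)p^{-1/2-\alpha'}}.
\]
Put $q=1+|\xi|$. Then $\E f_p=0$ and $f_p\ll p^{-1/2}\min(1,q\log p/L)$. Apply Lemma \ref{mult} with $h_p=|1+f_p|^2$ and $\varepsilon=\sqrt q/L$. The last expectation is at most $\|F\|^2$ times the exponential of
\[
\sqrt q+O\bigg(\sum_{p\le T}\frac{\min(1,q\log p/L)^2}p\Big(1+\frac L{\sqrt q\log p}\Big)\bigg)\ll\sqrt q+\log2q\ll\sqrt q,
\]
by \eqref{mertens}. The decay of $\tilde\psi$ now gives $C(\alpha)\ll\|F\|^2/L$. Cauchy's estimate then gives $C'(0)\ll\|F\|^2$.

Sum \eqref{dyadic} over $U=(3/2)^j\sqrt T$, $j\ge0$. Negative $t$ are handled by conjugation. For $|t|\le2\sqrt T$ we use the bound for $\sum|c_{h/k}|$ and the ordinary second moment of $\zeta$. Together with \eqref{MV}, this proves
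\begin{equation}\label{halfline}
\int_{\mathbb R}|\zeta B(\tfrac12+it)-1|^2|F(t)|^2e^{-2t^2/T^2}dt\ll T\|F\|^2.
\end{equation}

Finally, fix $\sigma$ and consider
\[
f(s)=(\zeta(s)B(s)-1)\,\frac{s-1}{s+1}\,e^{s^2/T^2}\sum_ra_rr^{\sigma-s}.
\]
By \eqref{halfline}, the integral of $|f|^2$ over $\Re s=\frac12$ is $\ll T^{1+2\theta(\sigma-1/2)}\|F\|^2$. The Dirichlet coefficients of $\zeta B-1$ vanish for $n\le\sqrt y$, so $\zeta B-1\ll y^{-1/2}$ on $\Re s=\frac52$. The integral over that line is therefore $\ll T^{1+4\theta}y^{-1}\|F\|^2=T^{1-6\theta}\|F\|^2$. The integral of $|f|^2$ over a vertical line is a logarithmically convex function of the abscissa. On $\Re s=\sigma$ it is thus $\ll T^{1+(2\theta-3\theta)(\sigma-1/2)}\|F\|^2$, as required.
\end{proof}

\subsection{Proof of Proposition \ref{Rmoments}}
We use $R^{10}\le(Q^*)^{20}+e^{20\lambda}$. Since $Q\ll1$ for $\sigma\ge2$, subharmonicity gives
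\[
Q^*(t)^{20}\ll1+L^2\int_{-2/L}^{2/L}\int_{1/2-1/L}^3\Big|\frac{Q(\sigma+it+i\tau)}L\Big|^{20}d\sigma\,d\tau.
\]
Apply \eqref{MV}, and then Lemma \ref{sums}(ii) with $b_p\ll p^{-\sigma}\log p/L$. Here $b^2\ll(1+L|\sigma-\frac12|)^{-1}$, so
\[
\int_{\cI}\Big|\frac{Q(\sigma+it+i\tau)}L\Big|^{20}|F(t)|^2dt\ll\frac{T\|F\|^2}{(1+L|\sigma-\frac12|)^{10}}.
\]
Integration over $\sigma$ and $\tau$ gives the required bound for $(Q^*)^{20}$.

The set on which $\lambda(t)=4$ contributes $O(T\|F\|^2)$. Suppose that $j<\lambda(t)\le j+1$ for an integer $j\ge4$. Then $j\le\log X$, and there is a zero with
\[
\frac j2<\big(\beta-\tfrac12\big)\log X\le\frac{j+1}2,\qquad|\gamma-t|\le\frac{6e^{3j/2}}{\log X}.
\]
The mean of $|\zeta B-1|^2$ over the disc of radius $1/\log X$ about this zero is at least $1$. Hence
\[
1\ll\log^2X\iint|\zeta B(\sigma+it+i\tau)-1|^2\,d\sigma\,d\tau,
\]
where the region is given by $\frac j2-1\le(\sigma-\frac12)\log X\le\frac j2+2$ and $|\tau|\le7e^{3j/2}/\log X$. Multiply by $|F(t)|^2$, integrate, and apply Lemma \ref{moll} to $F(\cdot-\tau)$. Since $\frac j2-1\ge\frac j4$ and $\theta/\delta\ge100$, we find that
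\[
\int_{\substack{t\in\cI\\ j<\lambda(t)\le j+1}}|F(t)|^2dt\ll e^{3j/2-25j}\,T\|F\|^2.
\]
Multiplying by $e^{20(j+1)}$ and summing over $j$ completes the proof.\qed

\section{Proof of Theorem \ref{main}}\label{s5}

We may suppose that $\Psi$ is large. Write $\cP=\sum_p\cP^{(p)}$, where $\cP^{(p)}$ consists of the terms $n=p,p^2$. In the random model these summands are independent and $O(p^{-1/2})$. Both they and their squares have mean zero, and $\E|\cP|^2=\Psi+O(1)$.

By the Berry--Esseen theorem in $\mathbb R^2$ \cite{B}, the error in the Gaussian approximation on convex sets is at most a constant times the sum of the normalised third absolute moments. That sum is $O(\Psi^{-3/2})$ here. After adjusting the variance we get
\begin{equation}\label{BE}
\mathbb P\big(\cP/\sqrt{\Psi/2}\in I_1+iI_2\big)=\Phi(I_1)\Phi(I_2)+O(1/\Psi).
\end{equation}

\subsection{Polynomial Approximation}
Put $\omega(y)=(1+|y|)^{-2}$, so that $\omega(y+y')\le\omega(y)(1+|y'|)^2$. Let
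\[
k(y)=\frac{y/4-\sin(y/4)}{y^3},\qquad G(y)=\int_{-\infty}^yk^2\Big/\int_{-\infty}^\infty k^2.
\]
On the real line $k\asymp\omega$ and $G(y)=\one_{y\ge0}+O(\omega(y))$. Both $k$ and $k^2$ are entire and $\ll e^{|\Im y|/2}(1+|y|)^{-2}$. Cauchy's estimate on a circle of radius $m$ therefore gives
\begin{equation}\label{derivs}
k^{(m)}(y),\ G^{(m)}(y)\ll\omega(y)\qquad\text{uniformly for }m\ge1,\ y\in\mathbb R.
\end{equation}

Let $Y_j$ be the sum of $\cP^{(p)}$ over the block $X^{3e^{-j}}<p\le X^{3e^{1-j}}$. Thus $\cP=Y_1+\dots+Y_J$ for some $J$. Put
\[
U_j=\frac{2|Y_j|^{2j}(1+|Y_j|^2)}{(2j)!},\qquad W=\prod_{j=1}^J(1+U_j).
\]
On each block $\sum1/p\ll1$, so Hoeffding's inequality gives $(\E|Y_j|^m)^{1/m}\ll\sqrt m$. For each fixed $m\ge1$ it follows that
\begin{equation}\label{Umom}
(\E U_j^m)^{1/m}\ll_m10^{-j},\qquad\E W^m\ll_m1.
\end{equation}

Let $S$ be either $\Re\cP$ or $\Im\cP$, and let $y_j$ be the corresponding part of $Y_j$. For a smooth function $g$, define
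\[
\cT g=\sum_{\substack{m_1,\dots,m_J\\0\le m_j<2j}}g^{(m_1+\dots+m_J)}(0)\prod_{j=1}^J\frac{y_j^{m_j}}{m_j!}.
\]
The length of $Y_j$ is $X^{6e^{1-j}}$, and $\sum je^{-j}$ converges. So $\cT g$, $W$ and all the other polynomials in this section have length $X^{O(1)}$, with an absolute exponent. We take $\delta$ so small that these lengths are at most $T^\theta$.

\begin{lem}\label{taylor}
If $a\in\mathbb R$ and $g$ is $k(\cdot-a)$ or $G(\cdot-a)$, then
\[
\cT g=g(S)+O\big(\omega(S-a)(W-1)\big).
\]
\end{lem}

\begin{proof}
Let $\mathcal R_j$ be the operator taking a function of $y_1,\dots,y_J$ to its Taylor remainder of order $2j$ in $y_j$ about $0$. Then $\cT g=\prod_j(1-\mathcal R_j)\,g(y_1+\dots+y_J)$. Let $\mathcal A$ be a nonempty set of indices. The integral form of the remainder and \eqref{derivs} give
\[
\Big|\prod_{j\in\mathcal A}\mathcal R_j\,g\Big|
\ll\sup_{0\le\tau_j\le1}\omega\Big(S-a-\sum_{j\in\mathcal A}\tau_jy_j\Big)\prod_{j\in\mathcal A}\frac{|y_j|^{2j}}{(2j)!}
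\le\omega(S-a)\prod_{j\in\mathcal A}U_j.
\]
Now sum over $\mathcal A$.
\end{proof}

\subsection{Intervals of Bounded Length}

\begin{prop}\label{smallball}
For every $a\in\mathbb R$ there are real polynomials $F_0,\dots,F_J$ of length $X^{O(1)}$ such that, for all values of the $\chi(p)$,
\[
\omega(S-a)^2W^2\le\sum_jF_j^2,\qquad\text{and}\qquad\sum_j\|F_j\|^2\ll\Psi^{-1/2}.
\]
\end{prop}

\begin{proof}
Put $S_j=\sum_{n>j}y_n$ and $W_j=\prod_{n>j}(1+U_n)$. Let $K_j$ be the polynomial $\cT k(\cdot-a)$ with $y_1,\dots,y_j$ set to zero. The proof of Lemma \ref{taylor} gives
\[
K_j=k(S_j-a)+O\big(\omega(S_j-a)(W_j-1)\big).
\]
Hence $K_j\ll\omega(S_j-a)W_j$ always. Moreover, there is an absolute $c>0$ such that $K_j\gg\omega(S_j-a)$ whenever $U_n\le c2^{-n}$ for all $n>j$.

Set $U_0=1$. Given $\chi$, let $j$ be the largest index with $U_j>c2^{-j}$, or $0$ if there is none. For this $j$,
\[
\omega(S-a)\ll K_j\big(1+(S-S_j)^2\big)2^jU_j.
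\]
So the first assertion holds if $F_j$ is a large constant times $K_j(1+(S-S_j)^2)2^jU_jW$.

The blocks with index at most $j$ are independent of the others. By H\"older's inequality and \eqref{Umom}, they contribute a factor $\ll(j+1)^44^j100^{-j}\ll2^{-j}$ to $\|F_j\|^2$. The Fourier transform of $k$ is bounded and supported in $[-\frac14,\frac14]$. Therefore
\[
\|F_j\|^2\ll2^{-j}\,\E[k(S_j-a)W_j^4]
\ll2^{-j}\int_{-1/4}^{1/4}\prod_{n>j}\big(|\E e^{i\xi y_n}|+O(10^{-n})\big)\,d\xi.
\]
Let $p_0$ be a large constant. At least $\Psi-O(1)$ blocks lie in $[p_0,\min(X,e^{1/u})]$. For a prime in this range, both parts of $\cP^{(p)}$ are $O(p^{-1/2})$ and have variance $\gg1/p$. So each such block has $|\E e^{i\xi y_n}|\le e^{-c'\xi^2}$ with an absolute $c'>0$. The integral is thus $\ll\Psi^{-1/2}$ for $j\le\Psi/2$, and it is $\ll1$ for every $j$. Summing over $j$ gives the second assertion.
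\end{proof}

Let
\[
R_*(t)=\max(R(t),R(t+v)),\qquad Z(t)=\frac2L\Im\cP_0'(t-v).
\]
In the model, $Z=\sum_pZ_p$ with $\E Z_p=0$ and $Z_p\ll p^{-1/2}\log p/L$. For a function $f(w)\ge0$ on $\mathbb C$, put
\[
\nu(f)=\frac1T\int_{t,\,t+v\in\cI}R_*(t)^{10}W(t+v)^2f(\cP(t+v))\,dt+\E\big[(1+|Z|)W^2f(\cP)\big].
\]
Suppose that $W^2f(\cP)\le\sum|F_j|^2$, where the $F_j$ have length $T^\theta$. Then $\nu(f)\ll\sum\|F_j\|^2$, by Lemma \ref{sums}(ii) and by Proposition \ref{Rmoments} applied to $F_j$ and $F_j(\cdot+v)$. We use this with Proposition \ref{smallball} and the inequality $\omega(y)\ll\sum_{m\in\mathbb Z}\omega(m)\omega(y-m)^2$. We also use it with the polynomials $W$ and $W\cP^2$. Uniformly in $a$, we obtain
\begin{equation}\label{nu}
\nu(\omega(\Re w-a))+\nu(\omega(\Im w-a))\ll\Psi^{-1/2},\qquad\nu(1)\ll1,\qquad\nu(|w|^4)\ll\Psi^2.
\end{equation}

\subsection{Completing the Proof of Theorem \ref{main}}
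Let $\cJ$ be the set of $t\in[2\sqrt T,T]$ with $|t+v|\ge2\sqrt T$. It consists of at most two intervals, and it omits only $O(\sqrt TL)$ of our zeros. If $\gamma\in\cJ$ and $|t-\gamma|\le1/L$, then Lemma \ref{approx} gives
\begin{equation}\label{atzero}
\cL(\rho+z)=\cP(t+v)+O(R_*(t)^2),\qquad\cP(\gamma+v)=\cP(t+v)+O(R_*(t)).
\end{equation}
We pass from sums to integrals as follows. Suppose that numbers $b_\rho\ge0$ satisfy $b_\rho\ll R_*(t)^9f(\cP(t+v))$ whenever $|t-\gamma|\le1/L$. Averaging over these $t$ and using Lemma \ref{approx}(i), we get
\begin{equation}\label{transfer}
\sum_{\gamma\in\cJ}b_\rho\ll N(T)\,\nu(f).
\end{equation}

It is enough to treat a quadrant $\mathcal Q=\{\Re w\ge a_1,\ \Im w\ge a_2\}$, in which either inequality may be strict. Put
\[
g(w)=G(\Re w-a_1)G(\Im w-a_2),\qquad\Omega(w)=\omega(\Re w-a_1)+\omega(\Im w-a_2).
\]
Then $|\nabla g|\ll\Omega$. Both $\one_{\mathcal Q}(w')$ and $g(w')$ equal $g(w)+O(\Omega(w)(1+|w'-w|)^2)$. By \eqref{atzero} and \eqref{transfer},
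\[
\sum_{\gamma\in\cJ}\one_{\mathcal Q}(\cL(\rho+z))=\int_{\cJ}g(\cP(t+v))\,dN(t)+O(N(T)\nu(\Omega)).
\]
Insert \eqref{RvM} and integrate its error term by parts. The boundary terms are trivially $O(\sqrt T)$. By Lemma \ref{approx}(ii), the derivative of $g(\cP(t+v))$ is $\ll LR_*(t)\Omega(\cP(t+v))$. Replacing $\log(t/2\pi)$ by $L$ costs $O(T)$. So the last integral equals
\[
\frac L{2\pi}\int_{\cJ}g(\cP(t+v))\big(1+Z(t+v)\big)\,dt+O(N(T)\nu(\Omega)+T).
\]

Let $F$ be the product of the two polynomials which Lemma \ref{taylor} attaches to the factors of $g$. Then $F=g(\cP)+O(\Omega(\cP)W^2)$. We replace $g(\cP)$ by $F$, apply \eqref{mean}, and then replace $F$ by $g(\cP)$ in the expectation. Since $Z(t+v)\ll R(t)$, this gives
\[
\frac1T\int_{\cJ}g(\cP(t+v))\big(1+Z(t+v)\big)\,dt=\E[g(\cP)(1+Z)]+O(\nu(\Omega)+T^{-1/2}).
\]
By independence,
\[
\E[g(\cP)Z]=\sum_{p\le X^3}\E\big[\big(g(\cP)-g(\cP-\cP^{(p)})\big)Z_p\big]
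\ll\E\,\Omega(\cP)\sum_{p\le X^3}\frac{\log p}{pL}\ll\nu(\Omega).
\]
Also $\E g(\cP)=\mathbb P(\cP\in\mathcal Q)+O(\nu(\Omega))$. Using \eqref{BE}, we conclude that
\begin{equation}\label{precise}
\frac1{N(T)}\sum_{0<\gamma\le T}\one_{\mathcal Q}(\cL(\rho+z))
=\prod_{j=1}^2\Phi\Big(\Big[\frac{a_j}{\sqrt{\Psi/2}},\infty\Big)\Big)+O\Big(\nu(\Omega)+\frac1\Psi\Big).
\end{equation}
The theorem now follows from \eqref{nu}.\qed

\section{Proof of Theorem \ref{criterion}}\label{s6}

\begin{lem}\label{perturb}
Let $A\ge1$. Suppose that for all but $\varepsilon N(T)$ of the zeros with $\gamma\in\cJ$, the number $x_\rho$ satisfies
\[
x_\rho=\Re\cL(\rho+z)+O(AR(t+v))\qquad\text{whenever }|t-\gamma|\le1/L.
\]
Then the proportion of zeros with $x_\rho/\sqrt{\Psi/2}\in I$ is $\Phi(I)+O(\varepsilon+A\Psi^{-1/2})$ for every interval $I$.
\end{lem}

\begin{proof}
Suppose that $\rho$ is not exceptional and that $a$ lies between $x_\rho$ and $\Re\cL(\rho+z)$. By \eqref{atzero},
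\[
1\ll R_*(t)^4\,\omega\Big(\frac{\Re\cP(t+v)-a}A\Big).
\]
Now $\omega(y/A)\ll\sum_{m\in\mathbb Z}\omega(m/A)\omega(y-m)$ and $\sum_m\omega(m/A)\ll A$. By \eqref{transfer} and \eqref{nu}, there are $O(AN(T)\Psi^{-1/2})$ such zeros for each $a$. Theorem \ref{main} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{criterion}]
By definition,
\begin{equation}\label{defect}
\Re\cL(\rho+z)-\ell(\rho,z)=\sum_{\rho'}\log^+\frac1{|\rho+z-\rho'|L},
\end{equation}
where one copy of $\rho$ is omitted from the sum. If $\eta(\rho,z)>y$, then Lemma \ref{approx}(i) shows that this is $\ll R(t+v)\log(1/y)$. So Lemma \ref{perturb} gives the inequality. The choice $y=e^{-\varepsilon\sqrt\Psi}$ shows that the stated condition is sufficient.

Conversely, suppose that $\Delta(z)\to0$. Then $\Re\cL(\rho+z)/\sqrt\Psi$ and $\ell(\rho,z)/\sqrt\Psi$ have the same Gaussian limit law. The difference of their arctangents is nonnegative and has mean tending to $0$. By tightness, \eqref{defect} is less than $\varepsilon\sqrt\Psi$ for all but $o(N(T))$ zeros. Since it is at least $\log(1/\eta(\rho,z))$, the condition is necessary.
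\end{proof}

\begin{proof}[Proof of Corollary \ref{cases}]
(a) On RH we have $\eta(\rho,z)\ge uL$. Take $y=\min(1,uL/2)$.

(b) If $|\rho+z-\rho'|\le1/L$, then one of $\rho,\rho'$ is at distance at least $(u-1/L)/2$ from the critical line. For $\gamma\in\cJ$ and $|t-\gamma|\le1/L$, Lemma \ref{approx}(i) then gives $R_*(t)\ge e^{\delta(uL-1)}$. By \eqref{transfer}, $\cN(z,1)\ll e^{-\delta uL}+T^{-1/2}$.

(c) Let $v_0$ be the centre of the subinterval, and form $\cJ$ with $v_0$. If $\gamma\in\cJ$ and $|t-\gamma|\le1/L$, the set of $v$ with $\eta(\rho,z)\le y$ has relative measure $\ll yR(t+v_0)$. By \eqref{transfer}, the mean of $\cN(z,y)$ over $v$ is $\ll y+T^{-1/2}$. Take $y=\Psi^{-11}$. By Markov's inequality, $\cN(z,y)\le1/\Psi$ outside a set of relative measure $O(\Psi^{-10})$.

(d) Fix $y$. Since $vL$ is bounded, $[vL-y,vL+y]$ lies in one of finitely many fixed intervals of length $4y$. So the pair correlation conjecture gives $\cN(z,y)\ll y+o(1)$ uniformly. Likewise, $\mathscr H_\alpha$ gives $\cN(0,y)\ll y^\alpha+o(1)$. Let $T\to\infty$ and then $y\to0$.
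\end{proof}

\begin{rem}
Assume RH, and let $z$ be as in \eqref{cicek}. Both $M(\rho+z)$ and $M_*(\rho,z)$ are $\ll R(t+v)(\log\log\log T+\log^+\frac1{uL})$. By Lemma \ref{perturb}, formula \eqref{cicek} itself holds without the pair correlation conjecture when $uL\ge\exp(-(\log\log\log T)^2)$.

For very small $z$ the centring $M_*$ has to be modified. Take $0<u,v\le L^{-2}$, where $v$ is not a difference of ordinates. Then $M_*=0$, while $\log|\zeta(\rho+z)|\le\Re\cL(\rho+z)-\log L+1$. Theorem \ref{main} shows that \eqref{cicek} fails for such $z$. This is the reason for the denominator in $\ell(\rho,z)$.
\end{rem}

\section{Proof of Theorem \ref{twothirds}}\label{s7}

\subsection{A Weighted Count of Isolated Zeros}
We adapt the argument of \cite{AF} to short intervals and polynomial weights, and we require the zeros counted to be well separated. Unweighted results on gaps, obtained from related ideas, appear in \cite{ARTZ,La2}. The rank--trace inequality \cite[Lemma 3.2]{AF} reads as follows. Let $A_1,A_2$ be Hermitian matrices, where $A_1\ge0$ has rank at most $r$ and $A_2$ has at most $b$ positive eigenvalues. Then
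\begin{equation}\label{ranktrace}
r\ge2\tr A_1+4\tr A_2-4b-\|A_1+A_2\|_{\rm HS}^2,
\end{equation}
where the norm is the Hilbert--Schmidt norm.

Given $H\ge1$, put $h=2\pi H/L$. Call a zero \emph{isolated} if $\beta=\frac12$ and $\eta(\rho,0)\ge e^{-H}$. Such a zero is simple. Let $n(t)$ be the number of isolated zeros with $\gamma\in[t,t+h]$, and let $I_0=[T/L,T-1]$.

\begin{prop}\label{isolated}
Given $\kappa<\kappa_0$, there are $H$ and $\theta_1>0$ such that, for large $T$ and all polynomials $F$ of length $T^{\theta_1}$,
\[
\int_{I_0}n(t)|F(t)|^2\,dt\ge\kappa HT\|F\|^2.
\]
\end{prop}

\begin{proof}
Choose a smooth, real, even $f$ with compact support in $(-\frac12,\frac12)$ such that $\int f^2=1$ and
\[
C_f:=\int f^4+\iint|a-b|f(a)^2f(b)^2\,da\,db<2-\kappa.
\]
This is possible because the Montgomery--Taylor choice, with $f(a)^2$ proportional to $\cos(\sqrt2a)$ on $[-\frac12,\frac12]$, gives $C_f=2-\kappa_0$ \cite[Lemma 5.6]{AF}. Let $\varphi(w)=\int f(a)e^{2\pi iaw}da$. Then $\int_{\mathbb R}\varphi^2=1$, and for every $m$
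\begin{equation}\label{PW}
\varphi(w),\ \varphi'(w)\ll_me^{\pi|\Im w|}(1+|w|)^{-m}.
\end{equation}
We shall take $H$ large, then $\theta_1\le\theta$ small in terms of $H$, and then $T$ large. Implied constants in this proof depend only on $f$. We write $\langle\cdot\rangle$ for the average over $I_0$ with weight $|F|^2$.

Put $w_\rho=(\gamma-t-i(\beta-\frac12))L/2\pi$. This multiset is invariant under conjugation. Hence the kernel
\[
K(x,x')=\sum_\rho\varphi(w_\rho-x)\varphi(w_\rho-x')\qquad(0\le x,x'\le H)
\]
is real and symmetric. Write $\tr K=\int_0^HK(x,x)\,dx$ and $\|K\|_{\rm HS}^2=\iint K^2$.

\emph{The averages of $K$.} Fix $x,x'$, and let
\[
q(\alpha)=\int_{\mathbb R}\varphi(w-x)\varphi(w-x')e^{-2\pi i\alpha w}\,dw.
\]
Then $|q|\le1$, and $q$ is supported in $[-\alpha_0,\alpha_0]$ for some $\alpha_0<1$ depending on $f$. The explicit formula \cite[\S5.5]{IK} and Stirling's formula give, uniformly for $t\in I_0$,
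\[
K(x,x')=q(0)-V(t)+o(1),\qquad V(t)=\frac2L\Re\sum_n\frac{\Lambda(n)}{n^{1/2+it}}\,q\Big(\frac{\log n}L\Big).
\]
The terms from the pole are negligible by \eqref{PW}. We have $\E V^2=\int|\alpha||q(\alpha)|^2d\alpha+o(1)$, and each prime contributes $O(p^{-1/2}\log p/L)$ to $V$. Lemma \ref{sums}(i), with $\varepsilon=\theta_1^{-1/2}/L$, gives
\[
\E[e^{\xi V}|F|^2]\le\|F\|^2\exp\big(\tfrac12\xi^2\,\E V^2+O(\theta_1^{1/2})\big)\qquad(-1\le\xi\le1).
\]
Take $\xi=\pm\theta_1^{1/8}$, and use $e^y\ge1+y$ and $\cosh y\ge1+y^2/2$. We obtain
\[
\E[V|F|^2]\ll\theta_1^{1/8}\|F\|^2,\qquad\E[V^2|F|^2]\le\big(\E V^2+O(\theta_1^{1/4})\big)\|F\|^2.
\]
For constant $c$, the quotient of two fractions occurring in $(c+V)F$ has numerator or denominator at most $T^{\alpha_0+2\theta_1}$. So the frequencies are $\gg T^{-\alpha_0-2\theta_1}$ apart. If $\alpha_0+2\theta_1<1$, then \eqref{MV} with $c=0,1$ transfers the last two estimates to $\langle V\rangle$ and $\langle V^2\rangle$. Therefore
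\[
\langle K(x,x)\rangle=1+O(\theta_1^{1/8}),\qquad
\langle K(x,x')^2\rangle\le q(0)^2+\int|\alpha||q(\alpha)|^2d\alpha+O(\theta_1^{1/8}).
\]
By Plancherel's theorem, $\int_{\mathbb R}|q(\alpha)|^2dx'=(f^2*f^2)(\alpha)$. So if $\theta_1$ is small in terms of $H$, then
\begin{equation}\label{traces}
\langle\tr K\rangle\ge H-1,\qquad\langle(\tr K)^2\rangle\ll H^2,\qquad\langle\|K\|_{\rm HS}^2\rangle\le C_fH+1.
\end{equation}

Let $N_t$ be the number of all zeros with $\gamma\in[t,t+h]$. By Lemma \ref{sums}(ii) and \eqref{mertens}, we have $\langle|\cP_0(t+h)-\cP_0(t)|^2\rangle\ll H$. Hence \eqref{RvM} and Proposition \ref{Rmoments} give
\begin{equation}\label{count}
\langle N_t\rangle=H+O(\sqrt H).
\end{equation}

\emph{A pointwise inequality.} Call $t$ typical if $R(t+m/L)\le(H+|m|)^{1/4}$ for all integers $|m|\le LT^{2/3}$. By Proposition \ref{Rmoments}, the other $t$ have total weight $\ll\sum_m(H+|m|)^{-5/2}\ll H^{-3/2}$.

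Let $t$ be typical. By \eqref{PW}, the zeros with $|\gamma-t|>T^{2/3}$ contribute $o(1)$ to $K$. Lemma \ref{approx}(i) applies to the others. It shows that $O((H+|y|)^{1/4})$ of them have $\Re w_\rho\in[y,y+1]$, and that these satisfy $e^{|\Im w_\rho|}\le(H+|y|)^{O(1)}$. Let $\cW$ be the multiset of the $w_\rho$ with $-\sqrt H\le\Re w_\rho\le H+\sqrt H$. Then
\[
|\cW|=N_t+O(H^{3/4})\ll H^{5/4}.
\]
By \eqref{PW}, the points outside $\cW$ contribute $O(H^{-10})$ to $K(x,x')$.

Join two members of $\cW$ when their distance is less than $e^{-H}$, and move each member to the centroid of its connected component. The new multiset $\cW'$ is still invariant under conjugation. No point has moved by more than $|\cW|e^{-H}$. So the kernel $K'$ formed from $\cW'$ satisfies $K'=K+O(H^{-10})$ on $[0,H]^2$.

Let $r$ be the number of real points of multiplicity one in $\cW'$. Any such point in $[0,H]$ comes from an isolated zero, so $r\le n(t)+O(H^{3/4})$. Regard $K'$ as an operator of finite rank on $L^2[0,H]$. Write $K'=A_1+A_2$, where $A_1$ comes from these $r$ points. Then $A_1\ge0$, and its rank and trace are at most $r$. A multiple real point contributes to $A_2$ a nonnegative operator of rank at most one. A conjugate pair contributes an operator $2(f_1\otimes f_1-f_2\otimes f_2)$, where $f_1$ and $f_2$ are the real and imaginary parts of $\varphi(w-\cdot)$. Hence $A_2$ has at most $(|\cW|-r)/2$ positive eigenvalues. By \eqref{ranktrace}, $r\ge4\tr K'-2|\cW|-\|K'\|_{\rm HS}^2$. It follows that
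\[
n(t)\ge4\tr K-2N_t-(1+1/H)\|K\|_{\rm HS}^2-O(H^{3/4}).
\]

If $t$ is not typical, this holds trivially after $4|\tr K|$ is subtracted from the right side. By \eqref{traces} and the Cauchy--Schwarz inequality, the subtraction changes the average by $O(H^{1/4})$. Using \eqref{traces} and \eqref{count}, we arrive at
\[
\langle n\rangle\ge(2-C_f)H-O(H^{3/4}).
\]
Since $2-C_f>\kappa$ and $\int_{I_0}|F|^2\sim T\|F\|^2$, the proposition follows for large $H$.
\end{proof}

\subsection{Completing the Proof of Theorem \ref{twothirds}}\label{s72}
Fix $H$ and $\theta_1$ as in Proposition \ref{isolated}, whose statement does not involve $\delta$. Now decrease $\delta$ so that the polynomials of Section \ref{s5} have length $T^{\theta_1}$. Implied constants may depend on $\kappa$. Take $z=0$ and $S=\Re\cP$. For $a<b$ put
\[
F=\cT G(\cdot-a)-\cT G(\cdot-b),\qquad\Omega=\omega(S-a)+\omega(S-b).
\]
By Lemma \ref{taylor}, $F^2=\one_{(a,b)}(S)+O(\Omega W^2)$. Let $\Phi_*$ be the Gaussian distribution function with mean $0$ and variance $\Psi/2$. Then \eqref{BE} and \eqref{nu} give
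\[
\|F\|^2=\Phi_*(b)-\Phi_*(a)+O(\Psi^{-1/2}).
\]

Let $\tilde R(t)$ be the maximum of $R(t+m/L)$ over integers $0\le m\le7H$. By Lemma \ref{approx} and \eqref{defect}, we have $n(t)\ll\tilde R(t)$, and every zero counted by $n(t)$ satisfies $\ell(\rho,0)=S(t)+O(\tilde R(t))$. For such a zero,
\[
F(t)^2\le\one_{(a,b)}(\ell(\rho,0))+O\big(\tilde R(t)^2\Omega(t)W(t)^2\big).
\]
Sum over these zeros and integrate over $I_0$. By \eqref{nu} with $v=-m/L$, the errors total $O(T\Psi^{-1/2})$. Each zero is counted for a set of $t$ of measure at most $h$. Proposition \ref{isolated} therefore gives
\begin{equation}\label{lower}
\#\{\text{isolated }\rho:0<\gamma\le T,\ a<\ell(\rho,0)<b\}\ge N(T)\big(\kappa(\Phi_*(b)-\Phi_*(a))-O(\Psi^{-1/2})\big).
\end{equation}
This is uniform in $a$ and $b$, and it proves the first assertion.

For the second, go through the isolated zeros in increasing order of $\ell(\rho,0)$. Select a zero when fewer than $\kappa N(T)\Phi_*(\ell(\rho,0))$ have been selected before it. Let $s(y)$ count the selected zeros with $\ell(\rho,0)\le y$. Clearly $s(y)\le\kappa N(T)\Phi_*(y)+1$. Let $y_0\le y$ be the largest value at which a zero was rejected, or $-\infty$ if there is none. Then $s(y_0)\ge\kappa N(T)\Phi_*(y_0)$, and every isolated zero with value in $(y_0,y]$ was selected. By \eqref{lower},
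\[
s(y)=\kappa N(T)\Phi_*(y)+O(N(T)\Psi^{-1/2})\qquad\text{for all }y.
\]
Starting from a slightly larger $\kappa$, we obtain the second assertion.\qed

\section{Proof of Theorem \ref{sharp}}\label{s8}

Assume RH and take $v=0$. In this section $\langle\cdot\rangle$ denotes the average over the zeros with $\gamma\in\cJ$. Put $U=\max(1,uL)$ and
\[
x_\rho=\log|\zeta(\rho+U/L)|=\Re\cL(\rho+U/L).
\]
The shifts $u$ and $U/L$ have the same $\Psi$. We first show that
\begin{equation}\label{bias}
\langle x_\rho\rangle\le-\frac{1-e^{-U}}U+o(1).
\end{equation}
For $0<\alpha\le1$, the Hadamard product gives
\begin{equation}\label{poisson}
\Re\frac{\zeta'}\zeta(\rho+\alpha)=\sum_{\gamma'}\frac\alpha{\alpha^2+(\gamma-\gamma')^2}-\frac12\log\gamma+O(1).
\end{equation}
Montgomery \cite{M} proved on RH that the even, nonnegative function
\[
\mathcal F(y)=\frac{2\pi}{TL}\sum_{0<\gamma,\gamma'\le T}\frac{4T^{iy(\gamma-\gamma')}}{4+(\gamma-\gamma')^2}
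\]
equals $(1+o(1))LT^{-2y}+y+o(1)$, uniformly for $0\le y\le1-\varepsilon$. For $\alpha=a/L$, the average of the sum in \eqref{poisson} is at least $(\frac12+o(1))L\int_{\mathbb R}\mathcal F(y)e^{-a|y|}dy$. Hence, uniformly for $a$ in compact subsets of $(0,\infty)$,
\[
\frac1L\Big\langle\Re\frac{\zeta'}\zeta(\rho+a/L)\Big\rangle\ge\int_0^1ye^{-ay}dy+o(1).
\]
Integrate over $U\le a\le U'$, where $U'\ge4/\delta$ is large and fixed. This gives
\[
\langle x_\rho\rangle\le\langle\log|\zeta(\rho+U'/L)|\rangle-\frac{1-e^{-U}}U+\frac1{U'}+o(1).
\]
By \eqref{logsel} and \eqref{transfer}, the average on the right is $\langle\Re D(\rho+U'/L)\rangle+O(e^{-\delta U'/2})$. The Landau--Gonek formula \cite{G} gives
\[
\sum_{0<\gamma\le T}n^{-i\gamma}=-\frac T{2\pi}\frac{\Lambda(n)}{\sqrt n}+O(\sqrt nL^2)\qquad(2\le n\le T).
\]
Since $D$ has nonnegative coefficients and length $X^3$, it follows that $\langle\Re D(\rho+U'/L)\rangle\le o(1)$. Letting $U'\to\infty$ proves \eqref{bias}.

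If $uL\ge1$, put $y_\rho=x_\rho=\ell(\rho,u)$. If $uL<1$, keep only the term $\gamma'=\gamma$ in \eqref{poisson} and integrate over $u\le\alpha\le1/L$. This gives $\ell(\rho,u)\le x_\rho+\frac12+o(1)$, including the limiting case $u=0$. In this case put $y_\rho=x_\rho+\frac35$. Since $\frac35<1-e^{-1}$, in both cases
\[
\ell(\rho,u)\le y_\rho\qquad\text{and}\qquad\langle y_\rho\rangle\le-c
\]
for some $c=c(A)>0$.

Let $e(a)=\langle\one_{y_\rho\ge a}\rangle-(1-\Phi_*(a))$, where $\Phi_*$ is again the Gaussian distribution function with variance $\Psi/2$. Then $\int_{\mathbb R}e(a)\,da=\langle y_\rho\rangle\le-c$. Let $C$ be a large constant. We claim that the range $|a|>C\sqrt\Psi$ contributes $O(1/C)+o(1)$ to this integral.

By \eqref{atzero}, \eqref{transfer} and \eqref{nu}, we have $\langle y_\rho^4\rangle\ll\Psi^2$. So the range $|a|>\Psi^{3/4}$ contributes $O(\Psi^{-1/4})$. In the remaining range we use \eqref{precise} with $a_2\to-\infty$, which gives
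\[
e(a)\ll\nu(\omega(\Re w-a))+\Psi^{-1}+\big(\Phi_*(a)-\Phi_*(a-1)\big).
\]
The last two terms contribute $O(\Psi^{-1/4}+1/C)$. By \eqref{nu}, the first contributes
\[
\int_{|a|>C\sqrt\Psi}\nu(\omega(\Re w-a))\,da\ll\frac{\nu(|w|^4)}{C^4\Psi^2}+\frac{\nu(1)}{C\sqrt\Psi}\ll\frac1C.
\]
This proves the claim.

If $C$ is large in terms of $c$, there is therefore an $a$ with $e(a)\le-c/(4C\sqrt\Psi)$. Since $\ell(\rho,u)\le y_\rho$, we conclude that $\Delta(u)\gg_A\Psi^{-1/2}$. The matching upper bound for $uL\ge1/A$ is Corollary \ref{cases}(a).\qed

\section*{Final Comments}

Two questions remain. The first is whether the spacing condition in Theorem \ref{criterion} holds for every $z$. At $z=0$ it asks only that $o(N(T))$ zeros have another zero within $\exp(-\varepsilon\sqrt{\log\log T})/\log T$. By that theorem, this is equivalent to Hejhal's law for the full sequence of zeros.

The second concerns the rate in that law. Suppose that the bound in $\mathscr H_\alpha$ holds at height $T$ with $y=(\log\log T)^{-1/\alpha}$. Then Theorem \ref{criterion} gives
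\[
\Delta(0)\ll_\alpha\frac{\log\log\log T}{\sqrt{\log\log T}},
\]
without RH or simplicity of the zeros. This saves a factor $\log\log\log T$ over \cite{C}. It still exceeds the lower bound of Theorem \ref{sharp} by the same factor.

\end{document}
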